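\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
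\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\begin{document}
\title{Outer Automorphism Groups of Full Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{von Neumann algebras; full factor; outer automorphism group; Polish group; reflexive representation; cotype}
\subjclass[2020]{46L10, 46L36, 46L40, 22A25, 46B85}

\begin{abstract}
We prove that the outer automorphism group of any separable full factor is a closed subgroup of the isometry group of a reflexive Banach space. Hence not every Polish group arises in this way. For instance, the homeomorphism group of a closed manifold is not isomorphic, even as an abstract group, to the outer automorphism group of any separable factor. We also prove that a Banach space which embeds in the outer automorphism group of a full factor has cotype $2$, so that $\rL^p$ admits such an embedding if and only if $p \leq 2$. Finally, we show that ``reflexive'' cannot be replaced by ``uniformly convex'', and we construct a full type $\III_1$ factor whose $\tau$-invariant is not induced by any unitary representation of $\R$.
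\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a factor which is \emph{separable}, i.e.\ has separable predual. Its automorphism group $\Aut(M)$ is a Polish group. The quotient $\Out(M)=\Aut(M)/\Inn(M)$ is Polish exactly when $\Inn(M)$ is closed, and Connes \cite{Co74} called such factors \emph{full}. For a $\II_1$ factor, this amounts to the absence of property Gamma. The topology of $\Out(M)$ is an important source of invariants. It defines Connes' $\tau$-invariant for type $\III_1$ factors \cite{Co74}, and its discreteness for factors of property (T) groups \cite{Co80} was the starting point of rigidity theory.

Deformation/rigidity theory has shown that many groups are of the form $\Out(M)$ for a $\II_1$ factor $M$. Ioana, Peterson and Popa \cite{IPP08} realized all second countable compact abelian groups, Popa and Vaes \cite{PV08} all finitely presented groups, Vaes \cite{Va08} all countable groups, and Falgui\`eres and Vaes \cite{FV08} all second countable compact groups. Further examples were given by Deprez \cite{De10}. Recently, Vaes \cite{Va25} realized a large class of Polish groups which contains every locally compact second countable group. These results lead to the following question.

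\begin{question}
Is every Polish group the outer automorphism group of a separable full factor?
\end{question}

To our knowledge, no Polish group was known not to occur, even as a closed subgroup of some $\Out(M)$. The group $\Aut(M)$ is a closed subgroup of the unitary group of $\rL^2(M)$, but this says little about its quotients. For example, the additive group of $\ell^1$ embeds in a unitary group, and every separable Banach space is a quotient of it.

Our main theorem gives a restriction which holds for full factors of arbitrary type. We write $\Iso(E)$ for the group of surjective linear isometries of a Banach space $E$, with the strong operator topology.

\begin{letterthm} \label{reflexive}
Let $M$ be a separable full factor. Then there exists a separable reflexive Banach space $E$ such that $\Out(M)$ is isomorphic, as a topological group, to a closed subgroup of $\Iso(E)$.
\end{letterthm}

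Megrelishvili \cite{Me01} proved that the group $\Homeo_+([0,1])$ of increasing homeomorphisms of the interval has no non-trivial continuous isometric representation on a reflexive space. So the answer to the question is negative. One can even remove both the topology and the fullness assumption from this conclusion.

\begin{lettercor} \label{homeo}
Let $M$ be a separable factor.
\begin{enumerate}[\rm (i)]
\item If $M$ is full, every group homomorphism $\Homeo_+([0,1]) \to \Out(M)$ is trivial. In particular, $\Out(M)$ is not a universal Polish group.
\item Whether $M$ is full or not, $\Out(M)$ is not isomorphic as an abstract group to $\Homeo_+([0,1])$, nor to $\Homeo(X)$ for any closed connected manifold $X$ of positive dimension.
\end{enumerate}
\end{lettercor}

The proof of Theorem \ref{reflexive} starts from the bimodule approach to fullness used by Bannon, Marrakchi and Ozawa \cite{BMO20}. By Connes' spectral gap theorem \cite{Co76}, the left and right actions of a full $\II_1$ factor on $\rL^2(M)$ generate a $C^*$-algebra which contains a rank one projection. In \cite[Proposition 3.2]{BMO20}, this projection is used to locate a copy of $\rL^2(M)$ in any bimodule weakly equivalent to it. Here we show that the projection persists, uniformly, when the two actions are twisted by automorphisms that are close to each other. The corresponding eigenvalue only depends on their outer classes. Locally it is a uniform limit of roots of Hilbert space kernels, and this produces weakly almost periodic functions on $\Out(M)$ with arbitrarily small support. Factors of arbitrary type are handled by passing to a continuous core, following the reduction in \cite{BMO20}.

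Our second main result is an obstruction of a different kind, which applies to abelian groups. By an \emph{embedding} of topological groups we mean a homomorphism that is a homeomorphism onto its range.

\begin{letterthm} \label{cotype}
Let $M$ be a separable full factor and $E$ a Banach space whose additive group embeds in $\Out(M)$. Then $E$ has cotype $2$. For $1 \leq p < \infty$, each of the groups $\ell^p$ and $\rL^p([0,1])$ embeds in the outer automorphism group of some separable full factor if and only if $p \leq 2$.
\end{letterthm}

The groups $\ell^p$, $1 \leq p<\infty$, all embed in isometry groups of reflexive spaces, because their norms are stable in the sense of \cite{KM81}. Thus Theorem \ref{cotype} does not follow from Theorem \ref{reflexive}, and the converse of Theorem \ref{reflexive} is false. We do not obtain a complete description of the Polish groups that occur.

Both theorems would be easy to explain if $\Out(M)$ always embedded in a unitary group. Our last result shows that it does not, and that in Theorem \ref{reflexive} one cannot even take $E$ to be uniformly convex. Recall that $\tau(M)$ is the weakest topology on $\R$ for which the modular homomorphism $\delta_M \colon \R \to \Out(M)$ is continuous.

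\begin{letterthm} \label{exotic}
There exist a separable full $\II_1$ factor $P$ and a non-trivial closed subgroup $G \subset \Out(P)$ such that every continuous isometric representation of $G$ on a Banach space of non-trivial type is trivial.

There also exists a separable full type $\III_1$ factor $M$ such that the closure of $\delta_M(\R)$ in $\Out(M)$ has the same property. In particular, every $\tau(M)$-continuous unitary representation of $\R$ is trivial.
\end{letterthm}

Connes \cite{Co74} showed that the topology induced by any injective separable unitary representation of $\R$ is the $\tau$-invariant of a full type $\III_1$ factor. By Theorem \ref{exotic} there are other $\tau$-invariants. By Theorem \ref{reflexive}, all of them are induced by one-parameter groups of isometries of reflexive spaces.

\section{Preliminaries}

\subsection{Polish groups}
We use the following standard facts (see \cite{Ke95}). A Borel homomorphism between Polish groups is continuous, and a continuous surjective one is open. A non-meager Borel subgroup of a Polish group is open. The range of an embedding between Polish groups is closed.

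A bounded continuous function $f$ on a topological group $G$ is \emph{weakly almost periodic} if its translates form a relatively weakly compact subset of $C_b(G)$. By Grothendieck's criterion \cite{Gr52}, this holds if and only if
\begin{equation} \label{double limit}
\lim_i \lim_j f(g_i^{-1}h_j)=\lim_j \lim_i f(g_i^{-1}h_j)
\end{equation}
for all sequences $(g_i)_i$, $(h_j)_j$ in $G$ for which both iterated limits exist.

\begin{thm}[\cite{St94, Me03}] \label{wap}
Let $G$ be a Polish group. Suppose that for every neighborhood $V$ of $1$ there is a weakly almost periodic function $f$ on $G$ which vanishes outside $V$ and satisfies $f(1) \neq 0$. Then $G$ embeds in $\Iso(E)$ for some separable reflexive Banach space $E$.
\end{thm}

\subsection{Type and cotype}
Let $\epsilon_1,\epsilon_2,\dots$ be independent uniform random signs. A Banach space $E$ has \emph{cotype $2$} if there is a constant $C$ such that $(\sum_i \|y_i\|^2)^{1/2} \leq C\, \EE \| \sum_i \epsilon_i y_i \|$ for all finite families $(y_i)_i$ in $E$. It has \emph{non-trivial type} if there are $p>1$ and $C$ such that $\EE \| \sum_i \epsilon_i y_i \| \leq C (\sum_i \|y_i\|^p)^{1/p}$ for all such families. Uniformly convex spaces have non-trivial type. We need Pisier's holomorphic semigroup theorem in the following form.

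\begin{thm}[\cite{Pi82}] \label{pisier}
Let $E$ be a complex Banach space of non-trivial type. There exist $\phi \in (0,\pi/2)$ and $C>0$ such that for every finite family $(p_j)_j$ of commuting contractive projections on $E$, we have
\[ \Big\| \prod_j \big(p_j+e^{-\zeta}(1-p_j)\big) \Big\| \leq C \quad \text{whenever } |\arg \zeta| < \phi. \]
\end{thm}

\subsection{Two inequalities}
Let $N$ be a von Neumann algebra with a faithful normal finite trace. If $a,b \in \rL^2(N)$ are self-adjoint, $x \in N$ and $h$ is an $L$-Lipschitz function on their spectra, then
\begin{equation} \label{lipschitz}
\| h(a)x-xh(b)\|_2 \leq L \|ax-xb\|_2.
\end{equation}
This follows from the joint spectral theorem for left multiplication by $a$ and right multiplication by $b$. Taking $h(t)=|t|$, $x=1$ and off-diagonal $2 \times 2$ matrices, one gets the inequality of Araki and Yamagami \cite{AY81}:
\begin{equation} \label{araki}
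\big\| |\xi|-|\eta| \big\|_2 \leq \sqrt{2}\, \|\xi-\eta\|_2 \quad \text{for all } \xi,\eta \in \rL^2(N).
\end{equation}

\subsection{The continuous core} \label{core}
Let $M$ be a separable type $\III_1$ factor with a faithful normal state $\varphi$. Its core $c(M)=M \rtimes_{\sigma^\varphi} \R$ is a $\II_\infty$ factor. Let $\lambda_t$ be the canonical unitaries and $\vartheta$ the dual action, whose fixed point algebra is $M$. We use two facts from \cite{CT77} and \cite[Chapter XII]{Ta03}.
\begin{itemize}
\item Every $\alpha \in \Aut(M)$ has a canonical extension $\widetilde{\alpha} \in \Aut(c(M))$. The map $\alpha \mapsto \widetilde{\alpha}$ is a continuous homomorphism onto the group of trace preserving automorphisms which commute with $\vartheta$. It sends $\Ad(u)$ to $\Ad(u)$ and $\sigma_t^\varphi$ to $\Ad(\lambda_t)$.
\item Every unitary $\vartheta$-cocycle is of the form $s \mapsto v^*\vartheta_s(v)$ with $v \in \cU(c(M))$.
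\end{itemize}

\subsection{Full factors} \label{full}
We equip $\Aut(M)$ with the topology of pointwise norm convergence on $M_*$. For a $\II_1$ factor, this is the topology of pointwise $\|\cdot\|_2$-convergence on $M$. The class of $\theta$ in $\Out(M)$ is denoted by $[\theta]$.

\begin{df}
Let $(M,\tau)$ be a $\II_1$ factor. A finite set $F \subset \cU(M)$ is \emph{admissible} if $1 \in F$ and there is $\kappa>0$ such that
\begin{equation} \label{gap}
\|\xi-\tau(\xi)1\|_2^2 \leq \kappa \sum_{u \in F} \|u\xi-\xi u\|_2^2 \quad \text{for all } \xi \in \rL^2(M).
\end{equation}
\end{df}

By \cite[Theorem 2.1]{Co76}, every finite set of unitaries in a full $\II_1$ factor is contained in an admissible set. For separable factors of arbitrary type, we use the following results.
\begin{enumerate}[(F1)]
\item If $M$ and $N$ are full, then $M \ovt N$ is full and the natural map $\Out(M) \times \Out(N) \to \Out(M \ovt N)$ is an embedding \cite{HMV19}.
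\item There is a full type $\III_1$ factor $Q$ such that $\delta_Q \colon \R \to \Out(Q)$ is an embedding \cite{Co74}. The core of any such factor is full \cite{Ma19}.
\item If a locally compact group $G$ acts continuously on a full factor $B$, and $G \to \Out(B)$ is injective with closed range, then $B' \cap (B \rtimes G)=\C$ and $B \rtimes G$ is a full factor \cite{MV21}.
\end{enumerate}

\section{Proof of the main theorem}

Let $M$ be a separable full $\II_1$ factor and $F$ an admissible set. For $\alpha,\beta \in \Aut(M)$ and $\xi \in \rL^2(M)$, put
\[ D_{\alpha,\beta}(\xi)=\Big( \sum_{u \in F} \|\alpha(u)\xi-\xi\beta(u)\|_2^2 \Big)^{1/2}, \qquad d(\alpha,\beta)=\inf_{\|\xi\|_2=1} D_{\alpha,\beta}(\xi). \]
We have $D_{\alpha,\beta}(\xi)^2=\langle H_{\alpha,\beta}\xi,\xi\rangle$, where
\[ H_{\alpha,\beta}\,\xi=\sum_{u \in F} \big( 2\xi-\alpha(u)\xi\beta(u)^*-\alpha(u)^*\xi\beta(u) \big). \]
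Thus $0 \leq H_{\alpha,\beta} \leq 4|F|$, and $d(\alpha,\beta)^2$ is the bottom of the spectrum of $H_{\alpha,\beta}$.

The substitutions $\xi \mapsto \xi^*$ and $\xi \mapsto v\xi w^*$, with $v,w \in \cU(M)$, show that $d$ is symmetric and only depends on the outer classes of $\alpha$ and $\beta$. Also $d(\gamma\alpha,\gamma\beta)=d(\alpha,\beta)$ for all $\gamma \in \Aut(M)$. So there is a bounded function $\ell_F$ on $\Out(M)$ such that
\[ d(\alpha,\beta)=\ell_F([\alpha]^{-1}[\beta]). \]
We write $|\alpha-\beta|_F=D_{\alpha,\beta}(1)$. This is a continuous pseudometric on $\Aut(M)$. For $v,w \in \cU(M)$, we have
\begin{gather}
D_{\alpha,\beta}(v)=D_{\beta,\alpha}(v^*)=|\alpha-\Ad(v)\beta|_F=|\Ad(v^*)\alpha-\beta|_F, \label{gauge} \\
D_{\alpha,\gamma}(vw) \leq D_{\alpha,\beta}(v)+D_{\beta,\gamma}(w). \label{triangle}
\end{gather}
Finally, \eqref{gap} gives $\|\xi-\tau(\xi)1\|_2 \leq \sqrt{\kappa}\, D_{\beta,\beta}(\xi)$ for every $\beta$.

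The first lemma says that the spectral gap survives twisting, with a constant that does not depend on the twist.

\begin{lem} \label{twisted gap}
There is a constant $C \geq 1$, depending only on $F$, such that the following hold for all $\alpha,\beta \in \Aut(M)$.
\begin{enumerate}[\rm (i)]
\item For all unit vectors $\xi,\eta \in \rL^2(M)$, we have
\[ \inf_{z \in \C} \|\xi-z\eta\|_2 \leq C\big(D_{\alpha,\beta}(\xi)+D_{\alpha,\beta}(\eta)\big). \]
\item The spectral subspace of $H_{\alpha,\beta}$ for the interval $[0,(4C)^{-2}]$ has dimension at most $1$.
\item There exists $v \in \cU(M)$ with $D_{\alpha,\beta}(v) \leq C\, d(\alpha,\beta)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $D=D_{\alpha,\beta}$ and let $\xi$ be a unit vector. Since $M$ is finite, $\xi=v|\xi|$ for some unitary $v$. We have $|\alpha(u)\xi|=|\xi|$ and $|\xi\beta(u)|=\beta(u)^*|\xi|\beta(u)$, so \eqref{araki} gives $D_{\beta,\beta}(|\xi|) \leq \sqrt{2}\,D(\xi)$. With $t=\tau(|\xi|) \in [0,1]$, we get
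\[ \|\xi-v\|_2^2=2(1-t) \leq 2(1-t^2)=2\big\||\xi|-t1\big\|_2^2 \leq 4\kappa D(\xi)^2. \]
Put $C_0=1+4\sqrt{\kappa|F|}$. As $D$ is a seminorm bounded by $2\sqrt{|F|}\,\|\cdot\|_2$, we obtain
\begin{equation} \label{near unitary}
\|\xi-v\|_2 \leq C_0D(\xi) \quad \text{and} \quad D(v) \leq C_0D(\xi).
\end{equation}
We claim that $C=(2+\sqrt{\kappa})C_0$ works.

(i) Let $w$ be the unitary associated in the same way with $\eta$, and put $z=\tau(w^*v)$. By \eqref{gauge} and \eqref{triangle},
\[ \|v-zw\|_2 \leq \sqrt{\kappa}\, D_{\beta,\beta}(w^*v) \leq \sqrt{\kappa}\,C_0\big(D(\xi)+D(\eta)\big). \]
Since $|z| \leq 1$, the claim follows from \eqref{near unitary}.

(ii) If this subspace contained two orthonormal vectors, then (i) would give $1 \leq 1/2$.

(iii) There is a unit vector $\xi$ with $D(\xi) \leq 2d(\alpha,\beta)$. This is clear if $d(\alpha,\beta)>0$. If $d(\alpha,\beta)=0$, then $0$ is an eigenvalue of $H_{\alpha,\beta}$ by (ii). Now apply \eqref{near unitary}.
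\end{proof}

\begin{lem} \label{topology}
For every admissible $F$, we have $\ell_F(g) \to 0$ as $g \to 1$ in $\Out(M)$. Conversely, every neighborhood of $1$ in $\Out(M)$ contains a set $\{ g \mid \ell_F(g) \leq c \}$ with $F$ admissible and $c>0$.
\end{lem}
\begin{proof}
The images in $\Out(M)$ of the sets $\{\theta \mid |\id-\theta|_F<\varepsilon\}$, for $F$ admissible and $\varepsilon>0$, form a basis of neighborhoods of $1$. We have $\ell_F([\theta]) \leq |\id-\theta|_F$. By Lemma \ref{twisted gap}(iii) and \eqref{gauge}, every $g$ has a representative $\theta$ with $|\id-\theta|_F \leq C\ell_F(g)$.
\end{proof}

The next lemma is the key point. The function $d$ is defined by an infimum over all unit vectors, but near the diagonal it can be computed from the single vector $1$, at a uniform rate.

\begin{lem} \label{kernels}
For every integer $p \geq 1$, there are a Hilbert space $\cH_p$ and a bounded continuous map $\Phi_p \colon \Aut(M) \to \cH_p$ with $\langle \Phi_p(\alpha),\Phi_p(\beta)\rangle \geq 0$ for all $\alpha,\beta$, such that
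\[ d(\alpha,\beta)^2=\lim_{p \to \infty} 4|F|\Big(1-\langle \Phi_p(\alpha),\Phi_p(\beta)\rangle^{1/p}\Big) \]
uniformly on the set of pairs $(\alpha,\beta)$ with $|\alpha-\beta|_F \leq (4C)^{-1}$.
\end{lem}
\begin{proof}
Consider the probability measure $\mu=\frac12\delta_1+\frac{1}{4|F|}\sum_{u \in F}(\delta_u+\delta_{u^*})$ on $\cU(M)$. Let $\cH_p=\rL^2(\mu^{*p};\rL^2(M))$, and let $\Phi_p(\alpha)$ be the function $w \mapsto \alpha(w)$. The positive contraction $T=1-\frac{1}{4|F|}H_{\alpha,\beta}$ is given by $T\xi=\int \alpha(w)\xi\beta(w)^*\, d\mu(w)$. Hence
\[ \langle T^p1,1\rangle=\int \tau(\alpha(w)\beta(w)^*)\, d\mu^{*p}(w)=\langle \Phi_p(\alpha),\Phi_p(\beta)\rangle. \]

Suppose that $D_{\alpha,\beta}(1) \leq (4C)^{-1}$. Then the spectral subspace in Lemma \ref{twisted gap}(ii) is non-zero. It is therefore spanned by a unit vector $\xi$ with $T\xi=\|T\|\xi$. By Lemma \ref{twisted gap}(i), $\xi$ is at distance at most $1/2$ from $\C1$, so $|\langle \xi,1\rangle|^2 \geq 3/4$. Since $T \geq 0$, we get
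\[ \tfrac34\|T\|^p \leq \langle T^p1,1\rangle \leq \|T\|^p. \]
Thus $\langle T^p1,1\rangle^{1/p}$ differs from $\|T\|=1-\frac{1}{4|F|}d(\alpha,\beta)^2$ by at most $1-(3/4)^{1/p}$.
\end{proof}

The following proposition reduces Theorems \ref{reflexive} and \ref{cotype} to the tracial case. The device of tensoring with a factor as in (F2) before taking the core comes from the proof of \cite[Theorem A]{BMO20}.

\begin{prop} \label{reduction}
For every separable full factor $M$, there is a separable full $\II_1$ factor $N$ such that $\Out(M)$ embeds in $\Out(N)$.
\end{prop}
\begin{proof}
Take $Q$ as in (F2) and put $M_1=M \ovt Q$. By (F1), $M_1$ is a full type $\III_1$ factor and $\delta=\delta_{M_1}$ is an embedding. By (F2), the core $c(M_1)$ is full. Write $c(M_1)=N \ovt \B(\ell^2)$ with $N$ a full $\II_1$ factor. By (F1), $\Out(N)$ is identified with the closed subgroup of $\Out(c(M_1))$ formed by the classes of trace preserving automorphisms. So the canonical extension defines a continuous homomorphism $q \colon \Out(M_1) \to \Out(N)$.

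The kernel of $q$ is $\delta(\R)$. Indeed, it contains $\delta(\R)$. If $\widetilde{\alpha}=\Ad(u)$, then $s \mapsto u^*\vartheta_s(u)$ is a continuous character of $\R$, because $\widetilde{\alpha}$ commutes with $\vartheta$. Hence $u \in \cU(M_1)\lambda_t$ for some $t$, and $[\alpha]=\delta(t)$.

The range of $q$ is the set of elements of $\Out(N)$ which commute with every $[\vartheta_s]$. One inclusion is clear. For the other, let $\beta$ be trace preserving with $\beta\vartheta_s\beta^{-1}=\Ad(v_s)\vartheta_s$ for all $s$. We may choose $s \mapsto v_s$ to be Borel. Then $v_s\vartheta_s(v_t)v_{s+t}^*$ is a scalar Borel $2$-cocycle on $\R$, and every such cocycle is a coboundary. After multiplying by scalars, $(v_s)_s$ is a Borel, hence continuous, $\vartheta$-cocycle. Write $v_s=v^*\vartheta_s(v)$. Then $\Ad(v)\beta$ preserves the trace and commutes with $\vartheta$, so it is a canonical extension.

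In particular, $q$ has closed range. By the open mapping theorem, it induces an embedding of $\Out(M_1)/\delta(\R)$ in $\Out(N)$. It remains to check that the continuous homomorphism $\Out(M) \to \Out(M_1)/\delta(\R)$ is an embedding. Suppose that $[\theta_n \otimes \id]\delta(t_n) \to 1$. By (F1), we have $\delta_Q(t_n) \to 1$ and $[\theta_n]\delta_M(t_n) \to 1$. The first convergence gives $t_n \to 0$, and the second then gives $[\theta_n] \to 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reflexive}]
By Proposition \ref{reduction}, we may assume that $M$ is a $\II_1$ factor. Let $V$ be a neighborhood of $1$ in $\Out(M)$. By Lemma \ref{topology}, we can choose an admissible set $F$, with constant $C$ as in Lemma \ref{twisted gap}, and then $\varepsilon>0$ such that $\{\ell_F<\varepsilon\} \subset V$ and $3C\varepsilon \leq (4C)^{-1}$. Put
\[ f=\max(\varepsilon^2-\ell_F^2,0). \]
Then $f(1)>0$ and $f$ vanishes outside $V$. By Theorem \ref{wap}, it suffices to show that $f$ is continuous and satisfies \eqref{double limit}.

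For continuity, view $f$ as a function on $\Aut(M)$. We only have to consider a point $\theta$ in the closure of $\{f>0\}$. Choose $\theta'$ with $f(\theta')>0$ and $|\theta-\theta'|_F<C\varepsilon$. By Lemma \ref{twisted gap}(iii) and \eqref{gauge}, there is an inner automorphism $\alpha$ with $|\alpha-\theta'|_F \leq C\varepsilon$. Then $\{\beta \mid |\alpha-\beta|_F<3C\varepsilon\}$ is a neighborhood of $\theta$. On this neighborhood, $\ell_F([\beta])^2=d(\alpha,\beta)^2$ is a uniform limit of continuous functions by Lemma \ref{kernels}.

Now let $(\alpha_i)_{i \geq 1}$ and $(\beta_j)_{j \geq 1}$ be sequences for which both iterated limits of $f([\alpha_i]^{-1}[\beta_j])$ exist. If both limits vanish, there is nothing to prove. Since $d$ is symmetric, we may assume that $\lim_i\lim_j f([\alpha_i]^{-1}[\beta_j])>0$. After passing to subsequences, we have $d(\alpha_i,\beta_j)<\varepsilon$ whenever $i \leq j$.

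We use Lemma \ref{twisted gap}(iii) to change representatives. First, we compose each $\beta_j$ with an inner automorphism so that $|\alpha_1-\beta_j|_F \leq C\varepsilon$. Next, we compose each $\alpha_i$, $i \geq 2$, with an inner automorphism so that $|\alpha_i-\beta_i|_F \leq C\varepsilon$. This does not affect the values of $f$, and now
\[ |\alpha_i-\beta_j|_F \leq |\alpha_i-\beta_i|_F+|\beta_i-\alpha_1|_F+|\alpha_1-\beta_j|_F \leq (4C)^{-1} \]
for all $i$ and $j$, in either order.

Let $\omega$ be a free ultrafilter on $\N$. For each $p$, the two iterated limits of $\langle \Phi_p(\alpha_i),\Phi_p(\beta_j)\rangle$ along $\omega$ coincide, since both are the inner product of the weak limits. The same is then true for the $p$-th roots. By the uniform convergence in Lemma \ref{kernels}, it is true for $d(\alpha_i,\beta_j)^2$, and hence for $f([\alpha_i]^{-1}[\beta_j])$. This proves \eqref{double limit}.
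\end{proof}

To treat factors which are not full in Corollary \ref{homeo}, we use the classical construction of automorphisms from central sequences.

\begin{lem} \label{involutions}
Let $M$ be a separable factor which is not full. Then $\Out(M)$ contains an infinite elementary abelian $2$-group.
\end{lem}
\begin{proof}
Fix a faithful normal state $\varphi$. By \cite[Theorem 3.1]{Co74} and \cite[Proposition 1.1.3]{Co75}, there is a sequence of projections $e_n \in M$ with $\varphi(e_n) \to t \in (0,1)$ which is centralizing, i.e.\ $\|e_n\psi-\psi e_n\| \to 0$ for all $\psi \in M_*$.

If $(q_j)_j$ is a finite partition of unity in $M$, then $y_n=\sum_j q_je_nq_j$ satisfies $y_n-e_n \to 0$ and $y_n-y_n^2 \to 0$ strongly. So the projections $1_{[1/2,1]}(y_n)$ commute with the $q_j$ and differ from $e_n$ by a strongly null sequence. By induction, we may therefore assume that the $e_n$ commute with each other. Put $s_n=1-2e_n$. After passing to a subsequence, we have $\sum_n \|\psi \circ \Ad(s_n)-\psi\|<\infty$ for all $\psi$ in a dense subset of $M_*$.

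Identify $K=(\Z/2\Z)^{\N}$ with the set of subsets of $\N$. The products $\theta_I=\prod_{n \in I}\Ad(s_n)$ of commuting involutions converge in $\Aut(M)$, and $I \mapsto \theta_I$ is a continuous homomorphism on $K$. The set $L=\{I \mid \theta_I \in \Inn(M)\}$ is a dense Borel subgroup of $K$. If it had finite index, it would be open, hence equal to $K$. We would get a Borel, hence continuous, homomorphism $K \to \cU(M)/\T$ which sends $\{n\}$ to the class of $s_n$. Then $|\varphi(s_n)| \to 1$, contradicting $|1-2t|<1$. So $K/L$ is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{homeo}]
(i) Every homomorphism from $\Homeo_+([0,1])$ to a Polish group is continuous \cite{RS07}, and every continuous isometric representation of this group on a reflexive space is trivial \cite{Me01}. So (i) follows from Theorem \ref{reflexive}.

(ii) The group $\Homeo(X)$ contains a copy of $\Homeo_+([0,1])$, acting radially on a ball inside a chart. By (i), a factor $M$ realizing one of the groups in (ii) cannot be full. But none of these groups contains an infinite elementary abelian $2$-group. Indeed, $\Homeo_+([0,1])$ is torsion free, and the rank of an elementary abelian $2$-group acting faithfully on $X$ is bounded \cite{MS63}. We conclude by Lemma \ref{involutions}.
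\end{proof}

\section{Banach spaces of outer automorphisms}

Throughout this section, $M$ is a separable full $\II_1$ factor and $F$ is an admissible set. Theorem \ref{cotype} will follow from the next inequality, whose constant does not depend on the dimension $n$. We denote by $b_1,\dots,b_n$ the canonical basis of $\Z^n$, and by $\EE$ the uniform average over a finite set.

\begin{thm} \label{cube}
There is a constant $C_1$, depending only on $F$, with the following property. For every $n \geq 1$ and every homomorphism $\pi \colon \Z^n \to \Out(M)$, there are $a_1,\dots,a_n \geq 0$ with $\sum_i a_i^2 \leq 1$ such that
\[ \ell_F(\pi(mb_i)) \leq C_1\Big( \big(\EE_{x \in \{0,1\}^n}\, \ell_F(\pi(x))^2\big)^{1/2}+ma_i \Big) \]
for all $i \leq n$ and all integers $m \geq 1$.
\end{thm}

The outline of the proof is the smoothing argument for metric cotype \cite{MN08, EMN19}: one replaces each point by the barycenter of a cube and applies Bessel's inequality. The difficulty is to define the barycenter of a family of outer classes. We use a spectral projection of a matrix of approximate intertwiners, in the spirit of the stability theorems for approximate representations \cite{GH17, DOT19}.

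Fix a family $(\theta_x)_{x \in \Z^n}$ in $\Aut(M)$. By Lemma \ref{twisted gap}(iii) and \eqref{gauge}, we can choose unitaries $v_{xy} \in M$ with
\[ v_{xx}=1, \qquad v_{yx}=v_{xy}^*, \qquad D_{\theta_x,\theta_y}(v_{xy}) \leq C\,d(\theta_x,\theta_y). \]
Let $N=M \ovt M\op$ and identify $M$ with $M \otimes 1$. For $v \in \cU(M)$, put $\widehat{v}=v \otimes (v^*)\op \in \cU(N)$. The map $v \mapsto \widehat{v}$ is a homomorphism which kills the scalars, and
\begin{equation} \label{phase}
\|\widehat{v}-1\|_2^2=2-2|\tau(v)|^2=2\|v-\tau(v)1\|_2^2.
\end{equation}

We work in $\widetilde{N}=N \ovt \B(\ell^2(\Z^n))$, with matrix units $e_{xy}$ and the trace for which $1 \otimes e_{xx}$ has trace $1$. For a non-empty finite set $\Omega \subset \Z^n$ and $u \in F$, put
\[ A_\Omega=\frac{1}{|\Omega|}\sum_{x,y \in \Omega}\widehat{v}_{xy} \otimes e_{xy}, \qquad \Theta(u)=\sum_{x \in \Z^n}\theta_x(u) \otimes e_{xx}. \]
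Then $A_\Omega$ is a self-adjoint contraction and $\Theta(u)$ is a unitary. Let $g(t)=\max(2t-1,0)$. The \emph{barycenter} of $\Omega$ is the tuple
\[ Y_\Omega=\big( g(A_\Omega)\Theta(u)g(A_\Omega) \big)_{u \in F}. \]
Note that $Y_{\{x\}}(u)=\theta_x(u) \otimes e_{xx}$. We compare such tuples with the pseudometric
\[ \rho(Y,Y')=\inf_{U \in \cU(\widetilde{N})}\ \max_{u \in F}\|UY(u)U^*-Y'(u)\|_2. \]
In the rest of this section, $s \lesssim t$ means that $s \leq C't$ for a constant $C'$ which depends only on $F$.

\begin{lem} \label{comparison}
For all $x,y \in \Z^n$, we have $d(\theta_x,\theta_y) \lesssim \rho(Y_{\{x\}},Y_{\{y\}})$. For every finite set $\Omega$ and every $z \in \Omega$, we have
\[ \rho(Y_\Omega,Y_{\{z\}}) \lesssim \big(\EE_{x \in \Omega}\, d(\theta_x,\theta_z)^2\big)^{1/2}. \]
\end{lem}
\begin{proof}
Suppose that $\|UY_{\{y\}}(u)-Y_{\{x\}}(u)U\|_2 \leq \varepsilon$ for a unitary $U$ and all $u \in F$. Since $d$ is bounded, we may assume that $\varepsilon \leq 1$. Let $a \in N$ be the $(x,y)$ entry of $U$. Then $\|\theta_x(u)a-a\theta_y(u)\|_2 \leq \varepsilon$ for all $u \in F$. The hypothesis for $u=1$ reads $2-2\|a\|_2^2 \leq \varepsilon^2$, so $\|a\|_2^2 \geq 1/2$. As an $M$-bimodule, $\rL^2(N)$ is a multiple of $\rL^2(M)$. Hence $d(\theta_x,\theta_y)^2\|a\|_2^2 \leq |F|\varepsilon^2$, which proves the first inequality.

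For the second, put $d_x=d(\theta_x,\theta_z)$ and $r=(\EE_{x \in \Omega}\, d_x^2)^{1/2}$. By \eqref{triangle}, applied to $v_{xz}v_{zy}$, we have $d(\theta_x,\theta_y) \lesssim d_x+d_y$. Thus $w_{xy}=v_{zx}v_{xy}v_{yz}$ satisfies $D_{\theta_z,\theta_z}(w_{xy}) \lesssim d_x+d_y$. By \eqref{gap} and \eqref{phase},
\[ \|\widehat{w}_{xy}-1\|_2 \lesssim d_x+d_y. \]
Consider the unitary $U=\sum_x \widehat{v}_{zx} \otimes e_{xx}$ and the rank one projection $p=|\Omega|^{-1}\sum_{x,y \in \Omega}e_{xy}$. The last estimate gives $\|UA_\Omega U^*-1 \otimes p\|_2 \lesssim r$. Since $g(p)=p$, we get $\|Ug(A_\Omega)U^*-1 \otimes p\|_2 \lesssim r$ from \eqref{lipschitz}. So, up to an error $\lesssim r$, the operator $UY_\Omega(u)U^*$ equals
\[ (1 \otimes p)U\Theta(u)U^*(1 \otimes p)=\big(\EE_{x \in \Omega}\, v_{zx}\theta_x(u)v_{zx}^*\big) \otimes p. \]
This is within $Cr$ of $\theta_z(u) \otimes p$. As $p$ is unitarily conjugate to $e_{zz}$, we are done.
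\end{proof}

The next lemma compares the barycenter of a set with that of one of its halves. It is important that the error is linear in a signed average over $\Omega$, since this allows the use of Bessel's inequality.

\begin{lem} \label{halving}
Let $\Omega' \subset \Omega$ be non-empty finite sets with $|\Omega|=2|\Omega'|$. Put
\[ S=\sum_{x \in \Omega'}1 \otimes e_{xx}-\sum_{x \in \Omega \setminus \Omega'}1 \otimes e_{xx}, \qquad a=\max_{u \in F}\|A_\Omega S\Theta(u)A_\Omega\|_2. \]
Then $\rho(Y_\Omega,Y_{\Omega'}) \lesssim a$.
\end{lem}
\begin{proof}
We work in the finite algebra $N \otimes \B(\ell^2(\Omega))$, and we write $X \approx X'$ if $\|X-X'\|_2 \lesssim a$. Put $A=A_\Omega$, $q=(1+S)/2$ and $A'=A_{\Omega'}=2qAq$. Since $1 \in F$, we have $ASA \approx 0$. For $W=\sqrt{2}\,qA$, we compute
\[ A'W-WA=\sqrt{2}\,qASA \approx 0, \qquad (A')^2-WW^*=2qASAq \approx 0. \]
Write $g(t)=t^2h(t)$, where $h$ is Lipschitz on $[-1,1]$. By \eqref{lipschitz}, we have $h(A')W \approx Wh(A)$. Therefore
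\[ g(A')=h(A')(A')^2 \approx h(A')WW^* \approx Wh(A)W^*=2qg(A)q. \]
Since $q$ commutes with $\Theta(u)$ and $g(A)S\Theta(u)g(A) \approx 0$, it follows that
\[ Y_{\Omega'}(u) \approx 2qg(A)(1+S)\Theta(u)g(A)q \approx 2qY_\Omega(u)q \]
for all $u \in F$.

Let $e=1_{[1/2,1]}(A)$ and $V=\sqrt{2}\,qe$. Then $2qY_\Omega(u)q=VY_\Omega(u)V^*$. Moreover $V^*V-e=eSe$ and $\|eSe\|_2 \leq 4\|ASA\|_2$. Since $|V|$ is supported under $e$ and $|\sqrt{t}-1| \leq |t-1|$ for $t \geq 0$, we get $|V| \approx e$. Write $V=U|V|$ with $U$ unitary. Then $V \approx Ue$, so $Y_{\Omega'}(u) \approx UY_\Omega(u)U^*$ for all $u \in F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
Choose $\theta_x$ with $[\theta_x]=\pi(x)$, and put $r=(\EE_{x \in \{0,1\}^n}\,\ell_F(\pi(x))^2)^{1/2}$. For $z \in \Z^n$, let $\Omega(z)=z+\{0,1\}^n$. By Lemma \ref{comparison}, we have $\rho(Y_{\Omega(z)},Y_{\{z\}}) \lesssim r$.

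Fix $\Omega=\Omega(z)$. The functions $\epsilon_i(w)=(-1)^{w_i}$, $i \leq n$, are orthonormal for the uniform probability measure on $\Omega$. Let $S_i=\sum_{w \in \Omega}\epsilon_i(w)\, 1 \otimes e_{ww}$, and put
\[ a_i(z)=\max_{u \in F}\|A_\Omega S_i\Theta(u)A_\Omega\|_2. \]
For $x,y \in \Omega$, the $(x,y)$ entry of $A_\Omega S_i\Theta(u)A_\Omega$ is
\[ \frac{1}{|\Omega|}\,\EE_{w \in \Omega}\big[ \epsilon_i(w)\,\widehat{v}_{xw}\theta_w(u)\widehat{v}_{wy} \big]. \]
By Bessel's inequality, the squared $\|\cdot\|_2$-norms of these entries, summed over $i$, are at most $|\Omega|^{-2}$. Summing over $x$, $y$ and $u$, we get
\begin{equation} \label{bessel}
\sum_{i=1}^n a_i(z)^2 \leq |F| \quad \text{for all } z \in \Z^n.
\end{equation}

The cubes $\Omega(z)$ and $\Omega(z+b_i)$ share a facet, which is a half of each of them. Applying Lemma \ref{halving} to both, we obtain
\[ \rho(Y_{\Omega(z)},Y_{\Omega(z+b_i)}) \lesssim a_i(z)+a_i(z+b_i). \]
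By Lemma \ref{comparison} and the triangle inequality, we have for every $z$
\[ \ell_F(\pi(mb_i))=d(\theta_z,\theta_{z+mb_i}) \lesssim r+\sum_{k=0}^m a_i(z+kb_i). \]
Now apply a translation invariant mean on $\Z^n$ in the variable $z$. If $\overline{a}_i$ denotes the mean of $a_i(\cdot)$, we get $\ell_F(\pi(mb_i)) \lesssim r+m\overline{a}_i$. By \eqref{bessel} and the Cauchy--Schwarz inequality, $\sum_i \overline{a}_i^2 \leq |F|$. We conclude by taking $a_i=|F|^{-1/2}\,\overline{a}_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cotype}]
By Proposition \ref{reduction}, we may assume that $M$ is a $\II_1$ factor. Let $\iota \colon E \to \Out(M)$ be an embedding. By Lemma \ref{topology}, there are an admissible set $F$ and $c>0$ such that $\ell_F(\iota(y)) \leq c$ implies $\|y\| \leq 1$. The function $\ell_F \circ \iota$ is bounded and tends to $0$ at $0$. By Markov's inequality, there is $\varepsilon \in (0,1)$ such that every $E$-valued random variable $y$ with finitely many values and $\EE\|y\| \leq \varepsilon$ satisfies
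\begin{equation} \label{small}
C_1\big(\EE\, \ell_F(\iota(y))^2\big)^{1/2} \leq c/2.
\end{equation}

Let $y_1,\dots,y_n \in E$ be non-zero vectors with $\EE\|\sum_i \epsilon_iy_i\| \leq \varepsilon$. Then $\|y_i\| \leq 1$ for all $i$. After changing the signs of some $y_i$, we may assume that $\|\sum_i y_i\| \leq \varepsilon$. Hence
\[ \EE_{x \in \{0,1\}^n}\Big\|\sum_i x_iy_i\Big\|=\frac12\,\EE\Big\|\sum_i y_i+\sum_i \epsilon_iy_i\Big\| \leq \varepsilon. \]
Apply Theorem \ref{cube} to $\pi(x)=\iota(\sum_i x_iy_i)$, and choose integers $m_i \geq 1$ with $1<m_i\|y_i\| \leq 2$. By \eqref{small},
\[ c<\ell_F(\iota(m_iy_i)) \leq c/2+C_1m_ia_i. \]
Thus $\|y_i\| \leq 4C_1a_i/c$, and $(\sum_i \|y_i\|^2)^{1/2} \leq 4C_1/c$. By homogeneity, $E$ has cotype $2$.

The spaces $\ell^p$ and $\rL^p([0,1])$ do not have cotype $2$ when $p>2$. When $p \leq 2$, they embed, by means of $p$-stable random variables, in the group $\rL^0([0,1],\R)$ with the topology of convergence in measure \cite[Chapter 8]{BL00}. The map which sends $f$ to the function $(s,t) \mapsto e^{itf(s)}$ embeds the latter group in $\cU(\rL^\infty([0,1]^2)) \cong \cU(L(\Z))$.

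It remains to embed $\cU(L(\Z))$ in $\Out(L(\F_3))$. Let $u_a,u_b,u_c$ be the canonical generators of $L(\F_3)$. For a unitary $w \in \{u_a\}''$, the element $wu_c$ is a Haar unitary which is free from $\{u_a,u_b\}''$. So there is an automorphism $\gamma_w$ which fixes $u_a,u_b$ and sends $u_c$ to $wu_c$. The map $w \mapsto \gamma_w$ is a continuous homomorphism. Suppose that $\Ad(v_n)\gamma_{w_n} \to \id$. Then $v_n$ asymptotically commutes with $u_a$ and $u_b$. The conjugation action of $\langle a,b\rangle$ on $\F_3 \setminus \{1\}$ has cyclic stabilizers, so $\ell^2(\F_3 \setminus \{1\})$ has no almost invariant vectors. Thus $\|v_n-\tau(v_n)1\|_2 \to 0$. It follows that $\gamma_{w_n} \to \id$ and $w_n \to 1$.
\end{proof}

\section{Subgroups without uniformly convex representations}

Abelian Polish groups without non-trivial unitary representations go back to Herer and Christensen \cite{HC75}. The example below is a first cohomology group of an action of $\F_2$, and is built from the first cohomology groups of finite graphs of large girth. The argument adapts an idea of Khot and Naor on quotients of the Hamming cube by codes \cite{KN06}, together with the use of Theorem \ref{pisier} on tail spaces by Mendel and Naor \cite{MN14}.

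Let $\Gamma=\langle a,b\rangle$ be a free subgroup of rank two and finite index in $\mathrm{SL}_2(\Z)$. Let $\Gamma_n$ be the kernel of $\Gamma \to \mathrm{SL}_2(\Z/3^n\Z)$, and let $X=\varprojlim \Gamma/\Gamma_n$ with its Haar measure. The translation action $\sigma$ of $\Gamma$ on $X$ is free. It has spectral gap by Selberg's theorem (see \cite{Lu94}). Hence $P=\rL^\infty(X) \rtimes \Gamma$ is a full $\II_1$ factor \cite{Ch82}.

Put $A=\rL^\infty(X)$ and $\cW=\cU(A) \times \cU(A)$. Since $\Gamma$ is free, every $w=(w_a,w_b) \in \cW$ defines an automorphism $\theta_w$ of $P$ which is the identity on $A$ and satisfies $\theta_w(u_s)=w_su_s$ for $s \in \{a,b\}$. The map $w \mapsto \theta_w$ is a continuous homomorphism. For $v \in \cU(A)$, put
\[ \partial v=(v\sigma_a(v)^*,v\sigma_b(v)^*) \in \cW, \]
so that $\theta_{\partial v}=\Ad(v)$. As $A$ is maximal abelian in $P$, the automorphism $\theta_w$ is inner if and only if $w \in \partial\,\cU(A)$. All eigenvalues of $\sigma_a$ on $\rL^2(X)$ are roots of unity. So $\theta_{(z,1)}$ is outer whenever $z \in \T$ is not a root of unity.

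\begin{lem} \label{no representation}
Let $E$ be a Banach space of non-trivial type and $\pi \colon \cW \to \Iso(E)$ a continuous homomorphism which is trivial on $\partial\,\cU(A)$. Then $\pi$ is trivial.
\end{lem}
\begin{proof}
After complexifying, we may assume that $E$ is complex. Consider the graph with vertex set $\Gamma/\Gamma_n$ and edge set $\cE_n=\Gamma/\Gamma_n \times \{a,b\}$, where $(g,s)$ goes from $s^{-1}g$ to $g$. Its girth $g_n$ tends to infinity, because the $\Gamma_n$ are normal and decrease to $\{1\}$. The tori $\T^{\cE_n}$ form an increasing sequence of compact subgroups of $\cW$ with dense union.

For $e \in \cE_n$, let $p_e$ be the average of $\pi$ over the $e$-th circle of $\T^{\cE_n}$. These are commuting contractive projections. Define the operator valued polynomial
\[ S_n(z)=\prod_{e \in \cE_n}\big(p_e+z(1-p_e)\big). \]
The eigenspaces of $\T^{\cE_n}$ span a dense subspace of $E$. On the eigenspace of a character $k \in \Z^{\cE_n}$, the operator $S_n(z)$ is multiplication by $z^{|\operatorname{supp} k|}$. If this eigenspace is non-zero, then $k$ is trivial on $\partial(\T^{\Gamma/\Gamma_n})$, which means that $k$ is a $1$-cycle of the graph. So either $k=0$ or $|\operatorname{supp} k| \geq g_n$. Therefore $S_n(z)-S_n(0)$ vanishes at $0$ to order at least $g_n$.

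By Theorem \ref{pisier}, the polynomials $S_n$ are uniformly bounded on
\[ O=\{0\} \cup \{e^{-\zeta} \mid \zeta \neq 0,\ |\arg \zeta|<\phi\}. \]
This is a connected open set which contains $[0,1)$. For any unit vectors $\xi_n \in E$ and $f_n \in E^*$, the functions $z \mapsto f_n(S_n(z)\xi_n-S_n(0)\xi_n)$ form a normal family on $O$. Each of their limit points vanishes to infinite order at $0$, hence vanishes identically. It follows that
\begin{equation} \label{tail}
\lim_n \|S_n(t)-S_n(0)\|=0 \quad \text{for all } t \in [0,1).
\end{equation}

On the other hand, $S_n(t)=\prod_e (t+(1-t)p_e)$ is the expectation of $\pi(w)$, where $w \in \T^{\cE_n}$ has independent coordinates which are equal to $1$ with probability $t$ and uniform in $\T$ otherwise. For $s \in \{a,b\}$, we have $\EE\|w_s-1\|_2^2=2(1-t)$, independently of $n$. Fix $\xi \in E$. By continuity of $\pi$, we get $\sup_n \|S_n(t)\xi-\xi\| \to 0$ as $t \to 1$. Together with \eqref{tail}, this shows that $S_n(0)\xi \to \xi$. But $S_n(0)\xi$ is fixed by $\T^{\cE_m}$ for all $m \leq n$. So $\xi$ is fixed by a dense subgroup of $\cW$, and hence by $\cW$.
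\end{proof}

\begin{proof}[Proof of Theorem \ref{exotic}]
Let $G$ be the closure of $\{[\theta_w] \mid w \in \cW\}$ in $\Out(P)$. We have seen that $G$ is non-trivial, and Lemma \ref{no representation} proves the first assertion.

For the second, we first find a dense one-parameter subgroup of $\cW$. By \cite[Chapter 5]{Ru62}, there is a Cantor set $K \subset \R$ which is a Kronecker set, i.e.\ every continuous function $K \to \T$ is a uniform limit of characters of $\R$. Choose a non-atomic probability measure $\nu$ on $K$ and identify $A \oplus A$ with $\rL^\infty(K,\nu)$. Then the characters $w(t) \colon k \mapsto e^{itk}$, $t \in \R$, are dense in $\cW$.

Take $Q$ as in (F2), with a faithful normal state $\psi$. Let $B=P \ovt Q$ and
\[ \beta_t=\theta_{w(t)} \otimes \sigma^\psi_{-t}, \qquad M=B \rtimes_\beta \R. \]
By (F1), $B$ is full and $t \mapsto [\beta_t]$ is an embedding of $\R$ in $\Out(B)$. By (F3), $M$ is a full factor and $B' \cap M=\C$. Let $\lambda_t \in M$ be the canonical unitaries.

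Each $\theta_w \otimes \id$ commutes with $\beta$, so it extends to an automorphism $\theta'_w$ of $M$ which fixes every $\lambda_t$. This defines a continuous homomorphism $j \colon \cW \to \Out(M)$. We claim that its kernel is $\partial\,\cU(A)$. Every $v \in \cU(A)$ is fixed by $\beta$, so $\theta'_{\partial v}=\Ad(v)$. Conversely, suppose that $\theta'_w=\Ad(u)$. Since $\theta'_w$ commutes with the dual action, $u$ is an eigenvector of the dual action, so $u \in \cU(B)\lambda_t$ for some $t$. Then $[\theta_w \otimes \id]=[\beta_t]$ in $\Out(B)$. By (F1), $t=0$ and $\theta_w$ is inner. This proves the claim.

The state $\tau \otimes \psi$ is $\beta$-invariant. So the modular group $(\sigma^M_t)_t$ of its dual weight fixes every $\lambda_s$ and restricts to $\id \otimes \sigma_t^\psi$ on $B$. Hence $\Ad(\lambda_t)\sigma^M_t=\theta'_{w(t)}$, that is,
\[ \delta_M(t)=j(w(t)) \quad \text{for all } t \in \R. \]
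The closure $G'$ of $\delta_M(\R)$ therefore equals the closure of $j(\cW)$. It is non-trivial. By Lemma \ref{no representation}, all its continuous isometric representations on spaces of non-trivial type are trivial.

The kernel of $\delta_M$ is a proper closed subgroup of $\R$. If it were non-zero, $G'$ would be a circle and would have a non-trivial character. Thus $\delta_M$ is injective, and $M$ is neither semifinite nor of type $\III_\lambda$ with $0<\lambda<1$. Type $\III_0$ factors are never full \cite{Co74}, so $M$ is of type $\III_1$. Finally, a $\tau(M)$-continuous unitary representation of $\R$ extends by continuity to $G'$, and is therefore trivial.
\end{proof}

\end{document}
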